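\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=0.9in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\gh}{\mathsf g}
\newcommand{\one}{\mathbf 1}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\Stab}{Stab}

\title{Anchored isoperimetry near criticality}
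\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a quantitative anchored isoperimetric inequality for supercritical percolation, uniformly over all infinite transitive graphs. If the degree is $d$ and $p_c=(1-\eps)p$, then the anchored profile of an infinite cluster is eventually at least $d^{-C}\exp(-C\log^2(2/\eps))$ times the profile of the graph, where $C$ is absolute. The same quantity bounds the exponential rate at which violations become unlikely. For graphs of exponential growth, we obtain a power of $\eps$. For general transitive graphs, the inequality was known only with an unspecified constant depending on the graph and on $p$. The proof combines a bisection argument with a new entropy inequality for two clusters conditioned to be disjoint.
\end{abstract}

\maketitle

\section{Introduction}

An infinite supercritical percolation cluster resembles its host graph at large scales. The resemblance weakens as the percolation parameter approaches its critical value, and it is natural to ask how quickly this can happen. We study this question for isoperimetry.

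Let $G=(V,E)$ be an infinite, connected, vertex-transitive graph of finite degree $d$, with a fixed vertex $o$. Write $G_p$ for Bernoulli bond percolation on $G$, $\PP_p$ for its law, $p_c$ for its critical probability, and $C_o$ for the cluster of $o$. We denote the edge boundary in a graph $H$ by $\partial_H$, and abbreviate $\partial_{G_p}$ to $\partial_p$. For an integer $n\ge1$ and a finite set $S\subseteq V$, put
\[
\Phi_G(n)\coloneqq\min\{|\partial_GW|: n\le |W|<\infty\},\qquad
\Phi_G(S)\coloneqq\min\{|\partial_GW|: S\subseteq W,\ |W|<\infty\}.
\]
The \emph{anchored isoperimetric profile} $\Phi_{H,o}(n)$ of an infinite graph $H$ is the least value of $|\partial_HW|$ over finite connected sets $W\ni o$ with at least $n$ vertices.

Benjamini, Lyons and Schramm~\cite{BLS} asked whether anchored isoperimetric inequalities survive percolation. Positive answers were given by Chen and Peres~\cite{CP} for nonamenable graphs and $p$ close to one, by Pete~\cite{Pete} for $\mathbb Z^k$, by Hermon and Hutchcroft~\cite{HH} for nonamenable transitive graphs, and by Martineau and Panagiotis~\cite{MP} under polynomial growth. Diskin, Lichev, Radhakrishnan, Sudakov and Verhoeven~\cite{DLRSV} then treated all transitive graphs. They proved that for every $p>p_c$ there is $c=c(G,p)>0$ with
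\begin{equation}\label{eq:anchored}
\PP_p\bigl(|C_o|=\infty,\ \Phi_{C_o,o}(n)<c\,\Phi_G(n)\bigr)\le \exp(-c\,\Phi_G(n))\qquad\text{for all }n\ge1.
\end{equation}

Much less is known about the size of $c$. Hutchcroft~\cite{H2} showed that the anchored Cheeger constant of slightly supercritical clusters has order $(p-p_c)^2$, up to a logarithm, under the $L^2$ boundedness condition. This condition was recently announced for all nonamenable transitive graphs~\cite{OAI}. On $\mathbb Z^k$, Duminil-Copin, Kozma and Tassion~\cite{DKT} bounded the closely related correlation length by $\exp(C|p-p_c|^{-2})$, and Feng~\cite{Feng} recently proved polynomial decay of the one-arm probability at $p_c$. We know of no explicit bound on $c$ that covers all transitive graphs.

Our main result gives such a bound. It is polynomial in the degree, quasi-polynomial in the distance to criticality, and involves no other feature of the graph.

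\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $G$ be an infinite connected transitive graph of degree $d$, let $p>p_c$, and put $\eps=1-p_c/p$ and
\[
c=d^{-C}\exp\bigl(-C\log^2(2/\eps)\bigr).
\]
Then, for every $m\ge1$,
\begin{equation}\label{eq:main}
\PP_p\bigl(\text{some finite $G_p$-connected $S\ni o$ has $\Phi_G(S)\ge m$ and $|\partial_pS|<cm$}\bigr)\le e^{-cm}.
\end{equation}
In particular, \eqref{eq:anchored} holds with this $c$, and $\PP_p(n\le|C_o|<\infty)\le\exp(-c\,\Phi_G(n))$ for every $n\ge1$.
\end{theorem}

The last two assertions follow by taking $m=\Phi_G(n)$. When the balls $\Lambda_r$ around $o$ grow exponentially, we get a polynomial bound. This covers amenable examples such as the lamplighter group.

\begin{theorem}\label{thm:exp}
If, in addition, $|\Lambda_r|\ge g^r$ for some $g>1$ and all $r$, then the conclusions of Theorem~\ref{thm:main} hold with $c=(\eps/2)^{C'}$, where $C'$ depends only on $d$ and $g$.
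\end{theorem}

Polynomial losses in both $d$ and $\eps$ are unavoidable. Indeed, \eqref{eq:main} with $m=d$ gives $\PP_p(|C_o|<\infty)\le e^{-cd}$, which on the regular tree forces $c=O(\eps/d)$ for small $\eps$. The natural conjecture is that $c=(\eps/d)^C$ works for every transitive graph. We do not prove this; Remark~\ref{rem:loss} locates the extra logarithm.

The proof of \eqref{eq:anchored} in~\cite{DLRSV} takes its constant from the supercritical sharpness theorem of Diskin, Easo, Radhakrishnan, Sudakov and Tassion~\cite{DERST}. That argument uses fully open balls as seeds. Their radius is obtained by a limiting argument, and the final constant is exponentially small in their volume. We show instead that \emph{every} set of quasi-polynomial size is a good seed. The main new tool says that two clusters conditioned to be disjoint are unlikely to leave a wide gap between them, and that this remains true under any further increasing conditioning on the two clusters.

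Section~\ref{s:outline} lists the external results that we use and sketches the argument. Section~\ref{s:proof} contains the proofs.

\section{Proof outline}\label{s:outline}

For a finite set $S$, let $t_q(S)$ be the number of edges of $\partial_GS$ whose outer endpoint lies in an infinite cluster of $G_q\setminus S$. Such edges are called \emph{touches}. We use the following reduction from~\cite{DLRSV}. It is Lemma~3.1 there, combined with inequality~(3) from the proof of Lemma~3.2. The lower bound on $\PP_q(t_q(S)\ge t)$ that enters that lemma is here equal to $1/2$.

\begin{proposition}[\cite{DLRSV}]\label{prop:reduction}
Let $p_c<q<p$, let $m\ge1$, and let $k,t$ be positive integers with $k\le(p-q)t/2$. Suppose that $\PP_q(t_q(S)\ge t)\ge1/2$ for every finite $S$ with $\Phi_G(S)\ge m$. Then the probability that some finite $G_p$-connected $S\ni o$ has $\Phi_G(S)\ge m$ and $|\partial_pS|\le k$ is at most
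\[
2\Bigl(\frac{4p}{p-q}\Bigr)^k\sum_{u\ge0}\sum_{i=0}^k\binom{3k+(d+1)u}{i}\exp\Bigl(-\frac{(p-q)\max\{t,u\}}{16}\Bigr).
\]
\end{proposition}

We parametrise percolation by a \emph{level} $\beta$, at which each edge is open with probability $1-e^{-\beta/d}$. Let $\bP_\beta$ be the corresponding law, $\beta_c$ the critical level, and $\theta(\beta)=\bP_\beta(|C_o|=\infty)$. Since $p_c<1$, the graph $G$ has superlinear growth. Writing $C$ for absolute constants from now on, we have
\begin{equation}\label{eq:facts}
1\le\beta_c\le C,\qquad \theta(\beta)\ge1-\beta_c/\beta,\qquad |\Lambda_r|\ge r^2/C.
\end{equation}
The bound $\beta_c\ge1$ follows from $p_c\ge1/d$, and $\beta_c\le C$ is \cite[Theorem~1.7]{HST}. The bound on $\theta$ is the mean-field bound~\cite{DT}. The volume bound is due to Tessera and Tointon; see the proof of \cite[Lemma~4.1]{HST}.

The heart of the proof is to show that every large set has many touches in expectation. Suppose that a set $L$ has few touches. We first find a set $R$, containing all but roughly $|L|$ vertices, such that the clusters $A$ and $B$ of $L$ and $R$, conditioned to be disjoint, have few edges between them. Now take a path from $L$ to $R$ and bisect it repeatedly. At each step we keep an interval with one end close to $A$ and the other close to $B$, where `close' refers to a connection through fewer than $v$ vertices. Suppose that clusters with size between $v$ and $|L|$ are rare. Our entropy inequality then shows that each bisection succeeds with probability at least $3/4$. So $A$ and $B$ nearly meet along many paths, and this is a contradiction unless paths from $L$ to $R$ are long.

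Clusters of intermediate size need not be rare. However, $\theta$ is at least of order $\eps$, so the possible sizes split into about $\log(1/\eps)$ ranges, within each of which they are rare. We apply the argument to each range in turn, with $L$ a finite cluster whose size is at the top of the range. These clusters are then shown to be wide, and they supply the local connections for the next range. In the end, a set of size $n$ with few touches has width about $n^{2/3}$. This is incompatible with quadratic growth.

Once large sets are known to be good seeds, a variant of the mid-point argument of~\cite{DERST} gives a number of touches that is linear in $\Phi_G(S)$. Proposition~\ref{prop:reduction} then finishes the proof.

\section{Anchored isoperimetry via bisection and sprinkling}\label{s:proof}

Put $\sigma=\beta_c\eps/16$ and $\beta_i=\beta_c+i\sigma$ for $1\le i\le6$. All these levels lie in $[1,C]$, and $\theta(\beta_1)\ge\eps/17$. We fix a sufficiently large absolute constant $M_0$.

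For $h\ge0$, add to $G$ a \emph{ghost} vertex $\gh$, joined to every vertex. Edges of $G$ have weight $w_e=1/d$, and ghost edges have weight $w_e=h$. Let $w(S,S')$ be the total weight of the edges between $S$ and $S'$. Each edge carries an independent exponential clock of rate $w_e$, and is open at level $\beta$ if its clock is at most $\beta$. The symbol $\lr$ refers to this enlarged graph, whereas $C_S$ always denotes the cluster of $S$ in $G$. `Off $S$' means after deleting the vertices of $S$. We write $K\to S$ if some edge between $K$ and $S$ is open.

For disjoint $S,R\subseteq V\cup\{\gh\}$, define
\[
\pi^{S,R}_\beta(y)=\bP_\beta(y\lr R\text{ off }S),\qquad
\phi_{\beta,h}(S,R)=\sum_{x\in S,\ y\notin S}w_{xy}\,\pi^{S,R}_\beta(y),
\]
with $\pi_\beta^{S,R}=0$ on $S$. We abbreviate $\phi_{\beta,h}(S)=\phi_{\beta,h}(S,\{\gh\})$. This quantity is increasing in $\beta$. It is also concave in $h$, because a cluster $K$ has an open ghost edge with probability $1-e^{-\beta h|K|}$. Hence
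\begin{equation}\label{eq:concave}
\phi_{\beta,ah}(S)\le a\,\phi_{\beta,h}(S)\qquad\text{for }a\ge1.
\end{equation}

We need two sprinkling estimates. The first goes back in spirit to Grimmett and Marstrand~\cite{GM}. It is a weak form of the gluing inequality proposed by Kozma and Nitzan~\cite{KN}.

\begin{lemma}\label{l:glue}
Let $\omega^-\subseteq\omega$ be naturally coupled percolations, with edge probabilities $1-e^{-a_e^-}$ and $1-e^{-a_e}$, where $a_e^-\le(1-\rho)a_e$ and $0<\rho\le 1$. Let $K$ be the $\omega^-$-cluster of $y$, and assume that almost surely $K$ is finite or meets $R$. Then
\[
\PP(y\lr R\text{ in }\omega)\ge\rho\,\EE\Bigl[\sup_{z\in K}\PP(z\lr R\text{ in }\omega)\Bigr].
\]
\end{lemma}
\begin{proof}
If $K$ meets $R$, then $y\lr R$. Otherwise condition on $K$. Let $Z$ be the sum of $a_e$ over the edges from $K$ to vertices that are joined to $R$ in $\omega$ off $K$. The conditioning does not affect $Z$. Thus $\EE[1-e^{-Z}]$ is the unconditional probability that the fixed set $K$ is joined to $R$, which is at least the supremum above. The conditional probability that $y\lr R$ is at least $\EE[1-e^{-\rho Z}]\ge\rho\,\EE[1-e^{-Z}]$.
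\end{proof}

The second is a version of \cite[Proposition~2.1]{H1}; see also \cite[Section~2]{DERST}. For finite $A\subseteq V$, let $W(A)$ be the total weight of the edges from $A$ to vertices that are joined off $A$ to $\gh$ or to infinity, including $\gh$ itself. For $h>0$, its mean at level $\beta$ is $\phi_{\beta,h}(A)$.

\begin{lemma}\label{l:two}
For every finite $S\subseteq V$, every $h\ge0$ and all $\beta,s>0$,
\[
\sum_{A\text{ finite}}\bP_{\beta+s}(C_S=A)\,e^{-(\beta+s)h|A|}\,\bE_\beta\bigl[e^{sW(A)}\bigr]\le1.
\]
\end{lemma}
\begin{proof}
Let $U$ be the set of vertices joined to $\gh$ or to infinity at level $\beta$. Let $A'$ be the cluster of $S$ off $U$ at level $\beta+s$. Let $\cE$ be the event that $S\cap U=\varnothing$, that $A'$ is finite, and that no edge between $A'$ and $U$ is open at level $\beta+s$. Conditioning on $U$ and $A'$ gives $\EE[\one_{\cE}e^{sw(A',U)}]\le1$.

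Suppose that, at level $\beta+s$, we have $C_S=A$ and all ghost edges at $A$ are closed. Then $\cE$ occurs, $A'=A$, and $w(A,U)$ equals $W(A)$ at level $\beta$. The latter depends only on edges that do not meet $A$. Summing over $A$ proves the lemma.
\end{proof}

Our main estimate is the following. Its proof is postponed to Subsection~\ref{s:bisect}.

\begin{proposition}\label{prop:seeds}
There is $n_0\le d^C\exp(C\log^2(2/\eps))$ such that every finite $A\subseteq V$ with $|A|\ge n_0$ satisfies
\[
\phi_{\beta_2,1/|A|}(A)\ge|A|^{1/10}.
\]
Under the hypothesis of Theorem~\ref{thm:exp}, one can take $n_0\le(2/\eps)^{C'}$ with $C'=C'(d,g)$.
\end{proposition}

Put $N=\lceil M_0d/\eps\rceil$ and $n_1=\max\{n_0,N^{200}\}$. Apply Lemma~\ref{l:two} with $h=1/n$, Jensen's inequality, and Proposition~\ref{prop:seeds}. For every finite $K$ with $|K|\ge n_1$, this gives
\begin{equation}\label{eq:seed}
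\bP_{\beta_3}(|C_K|<\infty)=\sum_{n\ge n_1}\bP_{\beta_3}(|C_K|=n)\le\sum_{n\ge n_1}e^{\beta_3-\sigma n^{1/10}}\le e^{-N^{10}}.
\end{equation}
We now upgrade this to a bound that is exponential in the minimum cut. As in~\cite{DERST}, we add clusters of mid-points one at a time. Here each cluster brings many touches, so we can afford to pay for its existence.

\begin{lemma}\label{l:linear}
Let $c_1=1/(N^9n_1)$. Then $\bP_{\beta_6}(|C_S|<\infty)\le\exp(-c_1\Phi_G(S))$ for every finite $S\subseteq V$.
\end{lemma}
\begin{proof}
Take $h=0$. Since $\Phi_G$ increases under inclusion, Lemma~\ref{l:two} reduces the claim to
\begin{equation}\label{eq:moment}
\bE_{\beta_5}\bigl[e^{\sigma W(A)}\bigr]\ge\exp(c_1\Phi_G(A))\qquad\text{for all finite }A.
\end{equation}
Fix $A$, and let $R_0$ be the complement of a ball containing $A$ and its neighbours. For $R\supseteq R_0$ disjoint from $A$, let $\PP^R$ be percolation on $G\setminus A$ in which the edges leaving $R$ have level $\sigma$ and all other edges have level $\beta_5$. Let $W$ be the weight of the edges from $A$ to vertices joined to $R$, and put $\cG(R)=\EE^R[e^{\sigma W}]$.

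Choose $R$ to minimise $\cG(R)e^{-\sigma w(A,R)/2}$. We have $w(A,R_0)=0$ and $W\ge w(A,R)$, so
\[
\cG(R_0)\ge\EE^R[e^{\sigma W/2}]\ge\exp(\sigma\,\EE^R[W]/2).
\]
As the ball grows, the upper limit of $\cG(R_0)$ is at most the left side of \eqref{eq:moment}. It therefore suffices to prove that $\EE^R[W]\ge\Phi_G(A)/(N^7n_1)$.

Let $D=V\setminus(A\cup R)$, and let $K_i(x)$ be the cluster of $x$ in $G[D]$ at level $\beta_i$. Say that $x\in D$ has type (a), (b) or (c) if the corresponding event below has probability at least $1/(4N)$:
\begin{enumerate}[(a)]
\item $K_4(x)$ is adjacent to $R$;
\item $w(K_4(x),A)\ge N^2$;
\item $K_3(x)$ is adjacent to $A$ and $|K_3(x)|<n_1$.
\end{enumerate}
Vertices of $R$ are given type (a), and vertices of $A$ type (c).

\emph{Every vertex has a type.} For $x\in D$, the cluster $K_3(x)$ is adjacent to $A\cup R$ with probability at least $\theta(\beta_3)\ge1/N$. If it is also smaller than $n_1$, then event (a) or (c) occurs. So condition on $K_3(x)=K$ with $|K|\ge n_1$. Consider percolation on $G$ with level $\sigma$ on $\partial_GK$ and level $\beta_4$ elsewhere. In this percolation, the cluster of $K$ within $D$ has the conditional law of $K_4(x)$. By Jensen's inequality and \eqref{eq:seed}, the whole cluster of $K$ is finite with probability
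\[
\bE_{\beta_4}[e^{-\sigma W(K)}]\le\bP_{\beta_4}(|C_K|<\infty)^{\sigma/\beta_4}\le e^{-N^9}.
\]
If events (a) and (b) both fail, closing edges of total weight less than $N^2$ makes that cluster finite. Hence they both fail with conditional probability at most $e^{N^3-N^9}\le1/(4N)$, and the assertion follows.

\emph{No vertex of type (b) has a neighbour of type (a).} Suppose that $x$ is such a vertex. By the Harris inequality, $K_4(x)$ satisfies both (a) and (b) with probability at least $1/(16N^3)$. Given such a value $K$, some edge between $K$ and $R$ is open with probability at least $1/N$. Given this as well, $W$ has the same law as under $\PP^{R\cup K}$, because the edges from $K$ to $D\setminus K$ have remaining level $\beta_5-\beta_4=\sigma$. The minimality of $R$ gives $\cG(R\cup K)\ge e^{\sigma N^2/2}\cG(R)$. Thus $\cG(R)\ge N^{-5}e^{N/2}\cG(R)$, which is absurd.

The vertices not of type (a) form a finite set containing $A$. Let $X$ consist of those among them that have a neighbour of type (a). Then $|X|\ge\Phi_G(A)/d$, and every vertex of $X$ has type (c).

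Under $\PP^R$, a vertex of type (a) is joined to $R$ with probability at least $1/(4N^2)$. Hence $d\,\EE^R[W]\ge|X\cap A|/(4N^2)$, and each vertex of $X\setminus A$ is joined to $R$ with probability at least $1/(4N^3)$. Lemma~\ref{l:glue} with $\rho=1/N$ now shows that, for $y\in D$,
\[
\PP^R(y\lr R)\ge\PP(K_3(y)\cap X\ne\varnothing)/(4N^4).
\]
Sum this over the neighbours $y\in D$ of $A$. The probabilities on the right add up to at least the expected number of level-$\beta_3$ clusters of $G[D]$ that meet $X$ and are adjacent to $A$. By (c), this is at least $|X\setminus A|/(4Nn_1)$. Altogether,
\[
\EE^R[W]\ge\frac{|X|}{32dN^5n_1}\ge\frac{\Phi_G(A)}{N^7n_1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:exp}]
Let $q=1-e^{-\beta_6/d}$. By concavity, $q\le(1+\eps/2)p_c$, so $p-q\ge\eps p/2\ge64/N$. Put $m_0=2N^4/c_1$ and $c=1/(Nm_0)$. By Proposition~\ref{prop:seeds}, this $c$ is at least as large as required in either theorem.

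If $m<m_0$, then $cm<1/N$. The event in \eqref{eq:main} then forces $C_o$ to be finite, which has probability at most $1-1/N\le e^{-cm}$.

Now let $m\ge m_0$. Put $t=\lfloor c_1m/(2N)\rfloor\ge N^3$ and $k=\lfloor t/N^3\rfloor=\lfloor m/m_0\rfloor\ge cm$. If $\Phi_G(S)\ge m$, then Lemma~\ref{l:linear} gives
\[
\EE_q\bigl[e^{-\beta_6t_q(S)/d}\bigr]=\bP_{\beta_6}(|C_S|<\infty)\le e^{-c_1m}.
\]
Consequently $\PP_q(t_q(S)<t)\le e^{Nt-c_1m}\le1/2$, and Proposition~\ref{prop:reduction} applies. We use the bound $\sum_{i\le k}\binom ji\le x^{-k}e^{xj}$ with $x=N^{-2}$, together with $\max\{t,u\}\ge(t+u)/2$. The probability in \eqref{eq:main} is then at most
\[
2N^{3k}e^{3k}e^{-2t/N}\sum_{u\ge0}e^{-u/N}\le N^{6k}e^{-2t/N}\le e^{-t/N}\le e^{-cm}.\qedhere
\]
\end{proof}

\subsection{Bisection and proof of Proposition~\ref{prop:seeds}}\label{s:bisect}

Fix a set $A_0$ of size $n$ with $\phi_{\beta_2,1/n}(A_0)<n^{1/10}$. Our task is to bound $n$. Put
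\[
M=\lceil M_0\eps^{-1}\log_2(4n)\rceil,\qquad s=M^{-8},\qquad \delta=e^{-80}.
\]
Note that $\theta(\beta_1)\ge1/M$ and $\beta_2-\beta_1\ge1/M$.

Let $h>0$. A \emph{pair} $(L,R)$ consists of disjoint nonempty subsets of $V\cup\{\gh\}$ such that $\gh\in R$ and $V\setminus R$ is finite. Given a level $\beta$, let $\mu=\bP_\beta(\,\cdot\mid L\nlr R)$, and let $A$ and $B$ be the sets of vertices joined to $L$ and to $R$, respectively. Given either of these sets, the configuration off it is ordinary percolation. Together with Russo's formula, this yields
\begin{equation}\label{eq:russo}
\cT_\beta(L,R)\coloneqq\EE_\mu[w(A,B)]=\EE_\mu[\phi_{\beta,h}(A,R)]=\EE_\mu[\phi_{\beta,h}(B,L)]=-\frac{d}{d\beta}\log\bP_\beta(L\nlr R).
\end{equation}
Call an event \emph{increasing} if it depends only on $(A,B)$ and is preserved when either set is enlarged.

We examine $A$ and $B$ by means of an independent percolation at a level $\beta_*\in[\beta_1,\beta]$, whose law we denote by $\bP_*$. Let $K_S(y)$ be the cluster of $y$ in $G\setminus S$ in this percolation, with $K_S(y)=\varnothing$ for $y\in S$. Put $T(v)=\bP_*(|C_o|\ge v)\ge1/M$. We say that $(v,h)$ is \emph{flat} if
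\[
\bP_*(|C_o|\ge v,\ o\nlr\gh)\le\delta\,T(v).
\]
The next statement is proved in Subsection~\ref{s:entropy}.

\begin{proposition}\label{prop:gap}
Let $(L,R)$ be a pair, let $\nu$ be $\mu$ conditioned on an increasing event of positive probability, and let $y\in V$.
\begin{enumerate}[\upshape(a)]
\item We have $\nu(y\in A\cup B)\ge\theta(\beta_*)/8\ge 1/(8M)$.
\item If $(v,h)$ is flat, then with $\nu$-probability at least $3/4$, either $y\in A\cup B$ or
\[
\bP_*\bigl(|K_{A\cup B}(y)|<v,\ K_{A\cup B}(y)\to A\cup B\bigr)\ge T(v)/2.
\]
\end{enumerate}
\end{proposition}

Near-meetings of $A$ and $B$ are converted into edges between them by following local connections, as in the work of Cerf~\cite{Cerf}. The next lemma controls the multiplicity.

\begin{lemma}\label{l:route}
Let $\beta\in[\beta_1,\beta_2]$, and let $S,R$ be disjoint, with either $\gh\in R$ or $V\setminus S$ finite. Consider a random measure on paths that are open at level $\beta-s$, start outside $S$, and stop on first hitting $S$. Suppose that the paths with any given last edge always have total mass at most $\ell$. Then the expected integral of $\pi^{S,R}_\beta$, evaluated at the starting point, is at most $M^9\ell\,\phi_{\beta,h}(S,R)$.
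\end{lemma}
\begin{proof}
Let $K(y)$ be the cluster of $y$ off $S$ at level $\beta-s$, in the enlarged graph. The integral is at most
\[
\ell\sum_{x\in S,\ y\notin S}\one_{\{xy\text{ open}\}}\sup_{z\in K(y)}\pi_\beta^{S,R}(z).
\]
The edge $xy$ is open with probability at most $\beta w_{xy}$, independently of $K(y)$. By Lemma~\ref{l:glue}, the supremum has mean at most $(\beta/s)\pi_\beta^{S,R}(y)$. Finally, $\beta^2/s\le M^9$.
\end{proof}

We average over translates of a path, as in the isoperimetric inequality of Coulhon and Saloff-Coste~\cite{CSC}. Let $\lambda$ be the left Haar measure on $\operatorname{Aut}(G)$ with $\lambda(\Stab_o)=1$. Then $\lambda\{\gamma:\gamma x=a\}=\lambda(\Stab_x)$ for all $x,a\in V$. The graph is \emph{unimodular} if $\lambda(\Stab_x)=1$ for every $x$. In that case $\lambda$ is also right-invariant and the mass-transport principle holds; see \cite[Section~8.2]{LP}. Define
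\[
\cN_z(L,R)=\lambda\{\gamma:\gamma o\in L,\ \gamma z\in R\}.
\]
Call $(x,y)\in V^2$ \emph{$\kappa$-cheap} at level $\beta$ if, for all $h>0$, all finite $S\subseteq V$ and all $R\ni\gh$ disjoint from $S$,
\[
\int\one_{\{\gamma x\in S\}}\,\pi^{S,R}_\beta(\gamma y)\,d\lambda(\gamma)\le\kappa\,\phi_{\beta,h}(S,R).
\]
By conditioning on $A$ and using \eqref{eq:russo}, this implies that, for every pair,
\begin{equation}\label{eq:cheap}
\int\mu(\gamma x\in A,\ \gamma y\in B)\,d\lambda(\gamma)\le\kappa\,\cT_\beta(L,R).
\end{equation}
At every level above $\beta_c$,
\begin{equation}\label{eq:geodesic}
(x,y)\text{ is $d^{2\ell+2}$-cheap whenever }\operatorname{dist}(x,y)\le\ell\text{ and }\lambda(\Stab_x)\le1.
\end{equation}
Indeed, follow a geodesic from $\gamma y\notin S$ to $\gamma x\in S$ until it enters $S$. By the Harris inequality, the value of $\pi^{S,R}_\beta$ at the last vertex outside $S$ is at least $d^{-\ell}\pi_\beta^{S,R}(\gamma y)$. A given entry edge has weight $1/d$, and arises for a set of $\gamma$ of measure at most $|\Lambda_\ell|\le d^{\ell+1}$.

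Next, we turn a set with few touches into a pair for which $\cT$ is small.

\begin{lemma}\label{l:halo}
Let $\beta\in[\beta_1+2s,\beta_2]$, and let $L\subseteq V$ satisfy $u\le|L|<2u$ and $\phi_{\beta,1/u}(L)\le\Psi$. Take $h=M/u$, and put
\[
L^*=\{\gh\}\cup\{y\in V:\pi_\beta^{L,\{\gh\}}(y)\ge1/(4M)\}.
\]
\begin{enumerate}[\upshape(a)]
\item If $y\notin L\cup L^*$, then its cluster $K$ in $G\setminus L$ satisfies $\bP_\beta(|K|<u,\ K\to L)\ge1/(2M)$.
\item $(L,L^*)$ is a pair, and at most $2M^2\Psi u$ vertices $z$ satisfy $\cN_z(L,L^*)\le|L|/2$.
\item For some $\beta'\in[\beta-2s,\beta-s]$ we have $\cT_{\beta'}(L,L^*)\le M^{19}\Psi$.
\end{enumerate}
\end{lemma}
\begin{proof}
With probability at least $\theta(\beta)\ge1/M$, either $K$ is infinite or $K\to L$. Also $(1-e^{-M})\bP_\beta(|K|\ge u)\le1/(4M)$, since $y\notin L^*$. This proves (a).

For (b), sum over the clusters $K$ of $G\setminus L$ and use (a):
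\[
\beta\Psi\ge\bE_\beta\sum_{K\to L}\bigl(1-e^{-\beta|K|/u}\bigr)\ge\frac1{2u}\,\bE_\beta\sum_{K\to L,\ |K|<u}|K|\ge\frac{|V\setminus(L\cup L^*)|}{4Mu}.
\]
The ghost edges at $L$ show that $|L|\le\Psi u$. Hence $|V\setminus L^*|\le M^2\Psi u$. Now (b) follows from the identity
\[
\sum_{z\in V}\bigl(|L|-\cN_z(L,L^*)\bigr)=|L|\,|V\setminus L^*|.
\]

For (c), apply Jensen's inequality, Lemma~\ref{l:glue} and \eqref{eq:concave}, in this order:
\[
-\log\bP_{\beta-s}(L\nlr L^*)\le\beta\,\phi_{\beta-s,h}(L,L^*)\le\frac{4M\beta^2}{s}\,\phi_{\beta,h}(L)\le\frac{4M^2\beta^2}{s}\,\Psi.
\]
The mean value theorem and \eqref{eq:russo} finish the proof.
\end{proof}

We now carry out the bisection. It is essential that powers of $M$ are lost only once, and not at every step.

\begin{lemma}\label{l:bisect}
Suppose that $G$ is unimodular, that $(v,h)$ is flat, and that $\beta\in[\beta_*+s,\beta_2]$. Assume that every $(x,y)$ with $\operatorname{dist}(x,y)\le r$ is $M^{23}v$-cheap at level $\beta$. Then, for every pair $(L,R)$, every integer $k\ge0$ and every $z\in\Lambda_{2^kr}$,
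\[
\cN_z(L,R)\le M^{26}\,2^{3k/2}\,v\,\cT_\beta(L,R).
\]
\end{lemma}
\begin{proof}
Write $T=T(v)$ and $\cT=\cT_\beta(L,R)$. Say that $y$ is \emph{close} to a set $S$ if
\[
y\in S\qquad\text{or}\qquad\bP_*\bigl(|K_S(y)|<v,\ K_S(y)\to S\bigr)\ge T/6.
\]
This property is increasing in $S$. Indeed, enlarging $S$ shrinks $K_S(y)$, and an open path from $y$ to $S$ must enter the larger set. Given $(A,B)$, say that $y$ is \emph{mixed} if
\begin{equation}\label{eq:mixed}
\bP_*\bigl(|K_{A\cup B}(y)|<v\le|K_A(y)|,\ K_{A\cup B}(y)\to A\bigr)\ge T/6.
\end{equation}

Suppose that $K=K_{A\cup B}(y)$ satisfies $|K|<v$ and $K\to A\cup B$. If $K\not\to A$, then $K_B(y)=K$ and $K\to B$. If $K\to A$, then $K_A(y)\to A$, and either $|K_A(y)|<v$ or the event in \eqref{eq:mixed} occurs. So, on the event in Proposition~\ref{prop:gap}(b), the vertex $y$ is close to $A$, close to $B$, or mixed.

Choose $o=x_0,x_1,\dots,x_{2^k}=z$ with consecutive distances at most $r$. Fix $\gamma$ with $\gamma o\in L$ and $\gamma z\in R$, and put $y_i=\gamma x_i$. Let $\cE_{i,j}$ be the increasing event that $y_i$ is close to $A$ and $y_j$ is close to $B$. For a dyadic interval $[i,j]$ with midpoint $l$, Proposition~\ref{prop:gap}(b) gives
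\[
\tfrac34\,\mu(\cE_{i,j})\le\mu(\cE_{i,l})+\mu(\cE_{l,j})+\mu(y_l\text{ is mixed}).
\]
Since $\mu(\cE_{0,2^k})=1$, iterating yields
\begin{equation}\label{eq:iterate}
(3/4)^k\le\sum_{i<2^k}\bigl(\mu(\cE_{i,i+1})+\mu(y_i\text{ is mixed})\bigr).
\end{equation}
The event $\{y_i\in A\cup B\}$ is also increasing. Two applications of Proposition~\ref{prop:gap}(a) therefore show that, given $\cE_{i,i+1}$, both $y_i$ and $y_{i+1}$ lie in $A\cup B$ with probability at least $(8M)^{-2}$. Hence
\begin{equation}\label{eq:ends}
\begin{split}
(8M)^{-2}\mu(\cE_{i,i+1})\le{}&\mu(y_i\in A,\ y_{i+1}\in B)+\mu(y_i\in B,\ y_i\text{ close to }A)\\
&+\mu(y_{i+1}\in A,\ y_{i+1}\text{ close to }B).
\end{split}
\end{equation}

We integrate these terms over $\gamma$. By \eqref{eq:cheap}, the first term on the right of \eqref{eq:ends} contributes at most $M^{23}v\cT$. By unimodularity, the second contributes at most
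\[
\EE_\mu\sum_{y\text{ close to }A}\pi_\beta^{A,R}(y).
\]
Fix $A$. For each $y$ with $|K_A(y)|<v$ and $K_A(y)\to A$, choose an open path from $y$ to $A$ through $K_A(y)$. Fewer than $v$ of these paths share a last edge. By Lemma~\ref{l:route} and \eqref{eq:russo}, the second term thus contributes at most $(6/T)M^9v\cT\le M^{11}v\cT$. The same argument, with $(B,L)$ in place of $(A,R)$, bounds the third term.

It remains to count mixed vertices. Condition on $A$, and let $y\in V\setminus A$. Consider the level-$\beta_*$ cluster of $y$ in the configuration that defines $A$ and $B$. It has the law of $K_A(y)$. If we also condition on a value of $B$ with $y\notin B$, it has the law of $K_{A\cup B}(y)$. Therefore
\[
\EE_\mu\bigl[\bP_*(|K_{A\cup B}(y)|<v\le|K_A(y)|)\bigm|A\bigr]\le\mu(y\in B\mid A)=\pi^{A,R}_\beta(y).
\]
The number of vertices for which the event in \eqref{eq:mixed} occurs is at most $v$ times the number of open edges $xy$ with $x\in A$ and $|K_{A\cup B}(y)|<v\le|K_A(y)|$. Each such edge is open with probability at most $\beta w_{xy}$, independently of these two clusters. So the expected number of mixed vertices is at most $(6/T)v\beta\cT\le M^2v\cT$.

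Integrating \eqref{eq:iterate} now gives $(3/4)^k\cN_z(L,R)\le2^kM^{26}v\cT$. Since $8/3<2^{3/2}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:seeds}]
We show that
\begin{equation}\label{eq:goal}
n\le d^C\exp(C\log^2M),
\end{equation}
and that $n\le M^{C'}$ under the hypothesis of Theorem~\ref{thm:exp}. This suffices, since $M=O(\eps^{-1}\log(4n))$.

\smallskip
\emph{Exponential growth and nonunimodular graphs.}
Let $Z_r$ be the set of endpoints of the paths of length at most $r$ from $o$ on which every vertex $x$ has $\lambda(\Stab_x)\le1$. If $G$ is unimodular, then $Z_r=\Lambda_r$. Otherwise, we use the identity
\[
\lambda(\Stab_x)/\lambda(\Stab_y)=|\Stab_xy|/|\Stab_yx|.
\]
Along some edge this ratio is a fraction $a/b>1$ in lowest terms. By transitivity, there is a path $o=x_0,x_1,\dots$ with this ratio at every step. The orbit $\Stab_ox_r$ lies in $Z_r$, and its size is divisible by $a^r$. Thus $|Z_r|\ge2^r$.

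Suppose, then, that $|Z_r|\ge g^r$ for all $r$, and that $n\ge d^8$. Put $\ell=\lfloor\log n/(8\log d)\rfloor$, and let $k\ge0$ be minimal with $g^{2^k}\ge d^{32}$. Then $d^{2\ell+2}\le n^{1/2}$ and $|Z_{2^k\ell}|\ge n^2$. Apply Lemma~\ref{l:halo} with $L=A_0$, $u=n$, $\beta=\beta_2$ and $\Psi=n^{1/10}$. We work with the pair $(L,L^*)$ at the resulting level $\beta'$, and take $\beta_*=\beta_1$.

Given $z\in Z_{2^k\ell}$, choose $o=x_0,\dots,x_{2^k}=z$ along a path as in the definition of $Z_{2^k\ell}$, with consecutive distances at most $\ell$. If $\gamma o\in L$ and $\gamma z\in L^*$, we bisect as in \eqref{eq:iterate}, now using the events $\{\gamma x_i\in A,\ \gamma x_j\in B\}$ and Proposition~\ref{prop:gap}(a). This gives
\[
\sum_{i<2^k}\mu(\gamma x_i\in A,\ \gamma x_{i+1}\in B)\ge(8M)^{-k}.
\]
By \eqref{eq:cheap} and \eqref{eq:geodesic}, it follows that $\cN_z(L,L^*)\le(16M)^kM^{19}n^{3/5}$. If this is at most $n/2$, then Lemma~\ref{l:halo}(b) gives $n^2\le2M^2n^{11/10}$. In all cases,
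\[
n\le\max\{d^8,M^{5k+50}\}.
\]
This is the bound needed for Theorem~\ref{thm:exp}. For nonunimodular graphs we may take $g=2$, so that $k^2\le C\log d$. Then \eqref{eq:goal} follows from $5k\log M\le k^2+7\log^2M$.

\smallskip
\emph{Unimodular graphs: choice of the ranges.}
We may assume that $n\ge4d^4$. Let $2^J\le n<2^{J+1}$. The function $\beta\mapsto\sum_{j=0}^{J+1}\bP_\beta(|C_o|\ge2^j)$ is increasing and bounded by $M$. Divide $[\beta_1,\beta_2]$ into $M^5$ equal intervals, and choose one, $[\beta_*,\beta^*]$, on which this function increases by at most $M^{-4}$. Its length is at least $M^{-6}$. This fixes $\beta_*$, and hence $T$.

Call a power of two $u$ \emph{popular} if $T(u)-T(2u)\ge M^{-3}$. Let $v_1$ be the power of two in $[d^4,2d^4)$. Given $v_i$, let $u_i$ be the smallest power of two $u\ge v_i$ such that either $u=2^J$, or $u$ is popular and $T(2u)\le(1-\delta/2)T(v_i)$. If $u_i=2^J$, we stop and put $I=i$. Otherwise we put $v_{i+1}=2u_i$. Since $T\ge1/M$, we have $I\le C\log M$.

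The last popular $u\in[v_i,u_i)$, if there is one, satisfies $T(2u)>(1-\delta/2)T(v_i)$. Each unpopular scale lowers $T$ by less than $M^{-3}$. Hence $T(u_i)\ge(1-\delta/2)T(v_i)-M^{-2}$. With $h=M/u_i$, we get
\[
\bP_*(|C_o|\ge v_i,\ o\nlr\gh)\le T(v_i)-T(u_i)+e^{-M}\le\delta\,T(v_i).
\]
So $(v_i,M/u_i)$ is flat.

Put $\Psi_i=M^9$ for $i<I$, and $\Psi_I=2n^{1/10}$. Let $k_i$ be the largest integer with
\[
2^{3k_i/2}\le\frac{u_i}{M^{46}\Psi_iv_i}.
\]
Set $r_1=1$ and $r_{i+1}=2^{\max\{k_i,0\}}r_i$. Finally, put $\alpha_i=\beta_*+5is$, and note that $\alpha_{I+1}\le\beta^*$. We claim that:
\begin{enumerate}[(i)]
\item for $i\le I$, every $(x,y)$ with $\operatorname{dist}(x,y)\le r_i$ is $M^{23}v_i$-cheap at all levels in $[\alpha_i,\beta_2]$;
\item for $i\le I+1$, we have $|\Lambda_{r_i}|\le M^{12}n^{11/10}$.
\end{enumerate}

\smallskip
\emph{Unimodular graphs: the induction.}
For $i=1$, claim (i) follows from \eqref{eq:geodesic}, and (ii) is clear. Assume both claims for some $i\le I$. We may suppose that $k_i\ge1$, since otherwise $r_{i+1}=r_i$. Put $u=u_i$ and $\beta=\alpha_i+2s$. Let $\cA$ be the family of sets $L$ with $u\le|L|<2u$ and $\phi_{\beta,1/u}(L)\le\Psi_i$. Lemma~\ref{l:halo}(c), Lemma~\ref{l:bisect} and the choice of $k_i$ give
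\begin{equation}\label{eq:wide}
\cN_z(L,L^*)\le u/M\le|L|/2\qquad\text{for all }L\in\cA\text{ and }z\in\Lambda_{r_{i+1}}.
\end{equation}
If $i=I$, then $A_0\in\cA$ by \eqref{eq:concave}. If $i<I$, then $u$ is popular. In that case the choice of $[\beta_*,\beta^*]$, together with Lemma~\ref{l:two} and Jensen's inequality, gives
\[
\bP_{\beta+s}(C_o\in\cA)\ge M^{-3}-M^{-4}-e^{2(\beta+s)-s\Psi_i}\ge M^{-3}/2.
\]
Either way, $\cA$ is nonempty. So \eqref{eq:wide} and Lemma~\ref{l:halo}(b) prove (ii) for $i+1$.

To prove (i) for $i+1\le I$, fix $z\in\Lambda_{r_{i+1}}$. Whenever a level-$(\beta+s)$ cluster $L$ belongs to $\cA$, let each of its vertices send mass $\lambda\{\gamma:\gamma o=x,\ \gamma z\in L^*\}/|L|$ to each $x\in L$. By the mass-transport principle and \eqref{eq:wide},
\[
\bP_{\beta+s}(C_o\in\cA,\ z\in C_o^*)=\bE_{\beta+s}\Bigl[\one_{\{C_o\in\cA\}}\frac{\cN_z(C_o,C_o^*)}{|C_o|}\Bigr]\le\frac12\,\bP_{\beta+s}(C_o\in\cA).
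\]
Thus $\bP_{\beta+s}(C_o\in\cA,\ z\notin C_o^*)\ge M^{-3}/4$.

Let $\cE$ be the event that the level-$(\beta+s)$ cluster $L$ of $o$ has fewer than $2u$ vertices, and that one of the following holds: either $z\in L$, or the level-$\beta$ cluster $K$ of $z$ has fewer than $u$ vertices and is joined to $L$ by an edge that is open at level $\beta+2s$. Given disjoint values of $L$ and $K$, such an edge exists with probability
\[
1-e^{-sw(K,L)}\ge(s/\beta)\bigl(1-e^{-\beta w(K,L)}\bigr).
\]
Lemma~\ref{l:halo}(a) therefore yields
\[
\PP(\cE)\ge\frac{M^{-3}}4\cdot\frac{s}{2\beta M}\ge M^{-13}.
\]

Now let $S$ be finite. Consider each $\gamma$ with $\gamma o\in S$ and $\gamma z\notin S$ for which the $\gamma$-translate of $\cE$ occurs. Take a path from $\gamma z$ to $\gamma o$, open at level $\beta+2s$ and lying within the one or two clusters given by that event, and stop it on hitting $S$. Suppose that it ends at $a$. Then either $\gamma o$ lies in the level-$(\beta+s)$ cluster of $a$ and this cluster has fewer than $2u$ vertices, or $\gamma z$ lies in the level-$\beta$ cluster of $a$ and this cluster has fewer than $u$ vertices. So the paths ending at $a$ have total $\lambda$-mass at most $3u$.

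By Lemma~\ref{l:route}, $(o,z)$ is $3M^{22}u$-cheap at every level from $\beta+3s=\alpha_{i+1}$ to $\beta_2$. Since $\lambda$ is right-invariant, the same holds for every image of $(o,z)$ under an automorphism. This proves (i).

\smallskip
\emph{Conclusion.} The ratios $2u_i/v_i$ telescope, so
\[
r_{I+1}\ge\prod_{i\le I}\frac12\Bigl(\frac{u_i}{M^{46}\Psi_iv_i}\Bigr)^{2/3}\ge M^{-40I}\Bigl(\frac{n^{9/10}}{d^4}\Bigr)^{2/3}.
\]
On the other hand, (ii) and \eqref{eq:facts} give $r_{I+1}^2\le M^{13}n^{11/10}$. Hence $n^{1/10}\le d^6M^{80I+13}$. Since $I\le C\log M$, this is \eqref{eq:goal}.
\end{proof}

\subsection{The entropy inequality and proof of Proposition~\ref{prop:gap}}\label{s:entropy}

Inequalities for three terminals, in the spirit of Proposition~\ref{prop:gap}(a), were obtained with decision trees by Gladkov and Zimin~\cite{GZ} and by Gladkov~\cite{Gladkov}. We use relative entropy, denoted by $H(\cdot\,\|\,\cdot)$, which allows for the additional increasing conditioning.

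Fix $\nu$ and $y$ as in the proposition. Explore the level-$\beta_*$ cluster of $y$ in the enlarged graph by a fixed rule. At each step, the rule examines a new edge from the current set to a vertex outside it, and adds that vertex if the edge is open. The \emph{transcript} is the sequence of answers. For $S\not\ni y$, let $Q_S$ be the law of the transcript when all edges meeting $S$ are declared closed.

The next lemma rests on two observations. The joint effect of $A$ and $B$ on the exploration is controlled by their separate effects, and each separate effect is controlled by monotonicity.

\begin{lemma}\label{l:entropy}
Let $\Omega\subseteq\{y\notin A\cup B\}$ be an event determined by $(A,B)$ with $\nu(\Omega)>0$. Put $\bar Q=\EE_\nu[Q_{A\cup B}\mid\Omega]$. Then
\begin{equation}\label{eq:ent1}
H(\bar Q\,\|\,Q_\varnothing)\le8\log\frac1{\nu(\Omega)}.
\end{equation}
If $\bP_*(K_{A\cup B}(y)\to A\cup B)\le\tau$ throughout $\Omega$, then also
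\begin{equation}\label{eq:ent2}
H(\bar Q\,\|\,Q_\varnothing)\le8\tau\Bigl(1+\log\frac1{\nu(\Omega)}\Bigr).
\end{equation}
\end{lemma}
\begin{proof}
Sample $(A,B)$ from $\nu(\cdot\mid\Omega)$, and then sample a transcript from $Q_{A\cup B}$. Expectations without a subscript refer to this experiment. It has finitely many outcomes, since $V\setminus R$ is finite. Let $\bar Q^A$ and $\bar Q^B$ be the conditional laws of the transcript given $A$ and given $B$. We first prove that
\begin{equation}\label{eq:split}
H(\bar Q\,\|\,Q_\varnothing)\le4\,\EE H(\bar Q^B\,\|\,Q_B)+4\,\EE H(\bar Q^A\,\|\,Q_A).
\end{equation}

For $\rho\in(0,1)$ and $x\in[0,1]$, let $f_\rho(x)$ be the relative entropy of $\mathrm{Bernoulli}(\rho(1-x))$ with respect to $\mathrm{Bernoulli}(\rho)$. We have $f_\rho(0)=f_\rho'(0)=0$ and
\[
f_\rho''(x)=\frac{\rho}{1-x}+\frac{\rho^2}{1-\rho+\rho x}.
\]
In particular, $f_\rho$ is convex. Integrate each of the two terms twice. The first gives a function between $\rho x^2/2$ and $\rho x^2$. The second gives a function whose ratio to $x^2$ is nonincreasing. Since $(a+b)^2\le2(a^2+b^2)$, it follows that
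\begin{equation}\label{eq:doubling}
f_\rho(a+b)\le4f_\rho(a)+4f_\rho(b)\qquad\text{for }a,b\ge0\text{ with }a+b\le1.
\end{equation}

Suppose that step $j$ examines an edge with outer endpoint $x_j$, whose probability of being open at level $\beta_*$ is $\rho_j$. Let $a_j$ and $b_j$ be the conditional probabilities of $x_j\in A$ and of $x_j\in B$, given the earlier answers. The answer is `open' with conditional probability $\rho_j(1-a_j-b_j)$. By the chain rule,
\[
H(\bar Q\,\|\,Q_\varnothing)=\EE\sum_jf_{\rho_j}(a_j+b_j).
\]
Let $a_j^B$ be the conditional probability of $x_j\in A$ when $B$ is given as well. If $x_j\in B$, then $a_j^B=0$, and the answer is `closed' under both $\bar Q^B$ and $Q_B$. The chain rule and Jensen's inequality therefore give
\[
\EE H(\bar Q^B\,\|\,Q_B)=\EE\sum_jf_{\rho_j}(a_j^B)\ge\EE\sum_jf_{\rho_j}(a_j).
\]
The symmetric bound holds for $b_j$. Now \eqref{eq:split} follows from \eqref{eq:doubling}.

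Next, we claim that
\begin{equation}\label{eq:density}
\bar Q^B\le Q_B/\nu(\Omega\mid B).
\end{equation}
Write $\nu=\mu(\cdot\mid\cE)$, with $\cE$ increasing. Run the exploration on the level-$\beta_*$ part of the configuration that defines $A$ and $B$. Given $(A,B)$ with $y\notin A\cup B$, its transcript has law $Q_{A\cup B}$. Fix $B$, and fix a possible transcript $\xi$ with final vertex set $K$. Under $\mu(\cdot\mid B)$, this transcript has probability $Q_B(\xi)$, and it depends only on edges meeting $K$.

Let $A'$ be the cluster of $L$ off $B\cup K$. It does not depend on edges meeting $K$, and it is always contained in $A$. It equals $A$ when the transcript is $\xi$ and $y\notin A$. Since $\cE$ is increasing,
\[
\mu(\xi,\ y\notin A,\ \cE\mid B)\le Q_B(\xi)\,\mu\bigl((A',B)\in\cE\mid B\bigr)\le Q_B(\xi)\,\mu(\cE\mid B).
\]
Thus $\nu(\xi,\Omega\mid B)\le Q_B(\xi)$, which is \eqref{eq:density}.

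It follows that $H(\bar Q^B\,\|\,Q_B)\le\log(1/\nu(\Omega\mid B))$. By Jensen's inequality,
\begin{equation}\label{eq:jensen}
\EE\log\frac1{\nu(\Omega\mid B)}\le\log\EE\frac1{\nu(\Omega\mid B)}\le\log\frac1{\nu(\Omega)}.
\end{equation}
The same argument applies with $A$ and $B$ exchanged, so \eqref{eq:split} gives \eqref{eq:ent1}.

Finally, under the natural coupling, the explorations with laws $Q_{A\cup B}$ and $Q_B$ agree unless $K_{A\cup B}(y)\to A$. Under the extra hypothesis, the total variation distance between $\bar Q^B$ and $Q_B$ is therefore at most $\tau$. We have $x\log x\le(x-1)(1+\log x)$ for $x\ge1$. Combining this with \eqref{eq:density} gives
\[
H(\bar Q^B\,\|\,Q_B)\le\tau\Bigl(1+\log\frac1{\nu(\Omega\mid B)}\Bigr),
\]
and likewise for $A$. Together with \eqref{eq:split} and \eqref{eq:jensen}, this proves \eqref{eq:ent2}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
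In each part, let $\Omega$ be the complement of the event in question. We may assume that $\nu(\Omega)>0$.

For (a), note that $\bar Q$ is supported on transcripts that end with a finite cluster. These have $Q_\varnothing$-probability at most $1-\theta(\beta_*)$. Hence $H(\bar Q\,\|\,Q_\varnothing)\ge-\log(1-\theta(\beta_*))$. By \eqref{eq:ent1},
\[
\nu(\Omega)\le(1-\theta(\beta_*))^{1/8}\le1-\theta(\beta_*)/8.
\]

For (b), write $T=T(v)$ and $K=K_{A\cup B}(y)$. If the cluster of $y$ in $G$ has at least $v$ vertices while $|K|<v$, then $K\to A\cup B$. Therefore, on $\Omega$,
\[
\bP_*(|K|\ge v)\ge T/2\qquad\text{and}\qquad\bP_*(K\to A\cup B)\le T/2+T.
\]
Let $\Xi$ be the set of transcripts that end with a cluster of at least $v$ vertices not containing $\gh$. Then $\bar Q(\Xi)\ge T/2$, whereas $Q_\varnothing(\Xi)\le\delta T$ by flatness. The variational formula for relative entropy, with test function $\log(1/\delta)\one_\Xi$, gives
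\[
H(\bar Q\,\|\,Q_\varnothing)\ge\bar Q(\Xi)\log\frac1\delta-\log\Bigl(1+\frac{Q_\varnothing(\Xi)}\delta\Bigr)\ge39T.
\]
Comparing this with \eqref{eq:ent2} for $\tau=3T/2$, we obtain $\nu(\Omega)\le e^{-2}<1/4$.
\end{proof}

\begin{remark}\label{rem:loss}
The passage from Proposition~\ref{prop:seeds} to the two theorems loses only a power of $d/\eps$. In the unimodular case, the square of the logarithm appears because there can be of order $\log M$ flat ranges, and each of them costs a power of $M$. The main obstacle to a polynomial bound by this method is thus to pass from one range to the next at constant cost.
\end{remark}

\end{document}
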